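\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Critical Lebesgue bounds imply scattering]{Inter-critical NLS in high dimensions:\\ critical Lebesgue bounds imply scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing equation $(i\partial_t+\Delta)u=|u|^pu$ in dimensions $d\geq5$, for every mass-supercritical and energy-subcritical power. We show that a solution with data in the critical Sobolev space is global and scatters as long as its scale-invariant Lebesgue norm $L_x^{dp/2}$ stays bounded. We assume no symmetry and no bound on any derivative of the solution.
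\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the long-time behavior of solutions to
\begin{equation}\label{nls}
(i\partial_t+\Delta)u=F(u):=|u|^pu,\qquad u(0)=u_0,
\end{equation}
where $u:\R_t\times\R_x^d\to\C$ and $\frac4d<p<\frac4{d-2}$. The rescaling $u\mapsto\lambda^{2/p}u(\lambda^2t,\lambda x)$ preserves the equation and the norms of both spaces in the embedding
\[
\dot H^{s_c}(\R^d)\subset L^{dp/2}(\R^d),\qquad s_c:=\tfrac d2-\tfrac2p\in(0,1).
\]
Neither norm is controlled by a conservation law.

\begin{definition}[Solution]\label{D:solution}
Let $I\ni0$ be an interval. A \emph{solution} on $I$ is a function that lies in $C_t\dot H_x^{s_c}\cap L_{t,x}^{p(d+2)/2}$ on compact subintervals and satisfies the Duhamel form of \eqref{nls}. It has \emph{maximal lifespan} if it admits no proper extension. It \emph{scatters forward in time} if $\sup I=\infty$ and $e^{-it\Delta}u(t)$ converges in $\dot H^{s_c}$ as $t\to\infty$. We write $S_J(u):=\int_J\int_{\R^d}|u|^{p(d+2)/2}\,dx\,dt$.
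\end{definition}

Most work at critical regularity has been guided by the following statement from \cite{KVsuper,M1}.

\begin{conjecture}\label{conj}
A maximal-lifespan solution that is bounded in $\dot H^{s_c}$ is global and scatters, and $S_\R(u)$ is controlled by that bound.
\end{conjecture}

The first inter-critical case, $(d,s_c)=(3,\frac12)$, is due to Kenig--Merle \cite{KM}. Murphy \cite{M1} proved the conjecture for $\frac12\le s_c\le\frac34$ when $d=3$, for $\frac12\le s_c<1$ when $d=4$, and for $\frac12<s_c<1$ when $d=5$. Later papers treated $s_c=\frac12$ in the other dimensions $d\geq2$ (Murphy \cite{M2}, Yu \cite{Yu}), the range $\frac12<s_c<1$ for $d\geq5$ (Gao--Zhao \cite{GZ}), and the range $\frac34<s_c<1$ for $d=3$ (Liu--Xu \cite{LX}); see also \cite{XF}. For $s_c<\frac12$ there are results for radial solutions \cite{GMY,M3}. Recent unconditional theorems, such as those of Su--Zhao \cite{SZ} and Ma--Miao--Song--Zheng \cite{MMSZ}, require data in $H^\sigma$ with $\sigma>s_c$.

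One may ask whether the Sobolev norm in Conjecture~\ref{conj} can be replaced by the Lebesgue norm, which depends only on $|u|$. For Navier--Stokes the analogous criterion is the theorem of Escauriaza--Seregin--\v Sver\'ak \cite{ESS}. For the focusing NLS, Merle--Rapha\"el \cite{MR} showed that the $L^{dp/2}$ norm of a radial finite-energy solution diverges at a finite blowup time. We answer the question for \eqref{nls} in high dimensions.

\begin{theorem}\label{T:main}
Let $d\geq5$ and $0<s_c<1$. Let $u:I\times\R^d\to\C$ be a maximal-lifespan solution to \eqref{nls} such that
\[
K:=\sup_{0\le t<\sup I}\|u(t)\|_{L^{dp/2}(\R^d)}<\infty.
\]
Then $\sup I=\infty$, the solution scatters forward in time, and
\[
\sup_{t\geq0}\|u(t)\|_{\dot H^{s_c}}+S_{[0,\infty)}(u)\le C\big(\|u_0\|_{\dot H^{s_c}},K\big)
\]
for a nondecreasing function $C$ depending only on $d$ and $p$. The same holds backward in time.
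\end{theorem}

Thus the a priori bound assumed in \cite{M1,M2,GZ} becomes a conclusion when $d\geq5$. By Sobolev embedding, Theorem~\ref{T:main} contains Conjecture~\ref{conj} in these dimensions for all $0<s_c<1$, without symmetry.

The theorem leaves two questions open. First, it is still conditional: we do not prove that $K$ is always finite. Second, it says nothing about $d=3,4$. In Section~\ref{S:mass} we need $|t-t'|^{-d/2}$ to be integrable at infinity on the quadrant $t'<0<t$, and this requires $d\geq5$.

\subsection{Outline of the proof of Theorem~\ref{T:main}}
The free evolution is unbounded on $L^{dp/2}$, so the usual construction of a minimal blowup solution is not available in that space. Moreover, this norm is invariant under Galilean boosts, so it does not locate a solution in frequency. We therefore take weak limits and prove a Liouville theorem, a strategy familiar from parabolic equations \cite{ESS,KNSS}. Write
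\[
\D G(t):=-i\int_{-\infty}^te^{i(t-t')\Delta}G(t')\,dt',\qquad \Phi_u(t):=\|u(t)\|_{L^{p+2}}.
\]

\begin{definition}[Ancient solution]
An \emph{ancient solution} is a function $U$ on $(-\infty,0]\times\R^d$ such that $\|U(t)\|_{L^{dp/2}}$ is bounded, $\Phi_U$ is locally bounded, and $U(t)=\D F(U)(t)$ for all $t\le0$. We call $U$ \emph{bounded} if $\Phi_U$ is bounded.
\end{definition}

The absence of a linear term means that no radiation comes in from $t=-\infty$. Theorem~\ref{T:main} follows from the next three results.

\begin{theorem}[Reduction to ancient solutions]\label{T:red}
If Theorem~\ref{T:main} fails, then there is a nonzero bounded ancient solution.
\end{theorem}

\begin{theorem}[Reduction to a soliton]\label{T:sol}
If there is a nonzero bounded ancient solution, then there is one, $W$, with the following property. There are $x_k,\xi_k\in\R^d$, indexed by the integers $k\le0$, such that the functions
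\begin{equation}\label{Wk}
W_k(t,x):=e^{-ix\cdot\xi_k-it|\xi_k|^2}W(k+t,\,x_k+x+2t\xi_k)
\end{equation}
form a precompact subset $\{W_k(t):k\le0,\ -1\le t\le0\}$ of $L^2(\R^d)$.
\end{theorem}

\begin{theorem}[No solitons]\label{T:none}
There is no solution $W$ as in Theorem~\ref{T:sol}.
\end{theorem}

The basic observation, Lemma~\ref{L:mass}, is that the Lebesgue bound alone makes $e^{-it\Delta}U(t)$ H\"older continuous in $L^2$. This replaces the Sobolev bound. Its proof is a one-sided form of the double Duhamel argument of \cite{CKSTT08,Tao}, with the mass identity taking the place of the second Duhamel formula.

Theorem~\ref{T:red} is proved in Section~\ref{S:red}. In Section~\ref{S:min} we minimize the Lebesgue norm among ancient solutions, in the spirit of \cite{KM06}, and show that a minimizer cannot concentrate at two very different scales at once. In Section~\ref{S:mass} we deduce finite mass and Theorem~\ref{T:sol}. The plan there, which is to break the scaling and then iterate, follows Killip--Vi\c san \cite{KV5} and Gao--Zhao \cite{GZ}, although we have no derivatives to work with.

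The soliton $W$ is not known to have finite momentum, and its velocity may drift. Dodson \cite{Dodson} faced the same two problems for the mass-critical equation. Like him, we combine a long-time estimate (Section~\ref{S:lts}) with an interaction Morawetz inequality truncated at high frequency (Section~\ref{S:mor}). We use the one-directional form \cite{CGT,PV} of the inequality of \cite{CKSTT04}, and we truncate it by replacing derivatives with finite differences.

\section{Notation and useful lemmas}

\subsection{Some notation}
Throughout, $d\geq5$ and $s:=s_c$. Implicit constants may depend on $d$, $p$, and the bound $K$ for the critical Lebesgue norm. We write $\|\cdot\|_\rho$ for the $L^\rho(\R^d)$ norm and $\langle f,g\rangle=\int f\bar g$. Set
\[
q=\tfrac{dp}2=2+ps,\quad \theta=\tfrac q{p+2},\quad a=\tfrac{p+2}{1-s},\quad 2^*=\tfrac{2d}{d-2},\quad \tfrac1r=1-\tfrac{p+1}q .
\]
Then $\max\{2,p+1\}<q<p+2<2^*<r<\infty$ and
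\[
\tfrac pa=1-\theta,\qquad \theta-\tfrac2a=s.
\]
Our controlling norm, of the type used in \cite{Kato}, is $X(J):=L_t^aL_x^{p+2}(J\times\R^d)$.

The transformations
\begin{equation}\label{sym}
u\mapsto\lambda^{2/p}e^{-ix\cdot\xi_0-it|\xi_0|^2}u\big(t_0+\lambda^2t,\ x_0+\lambda(x+2t\xi_0)\big)
\end{equation}
preserve the equation and the $L^q$ and $X$ norms. They multiply $\Phi_u$ by $\lambda^{2/a}$ and the $L^2$ norm by $\lambda^{-s}$. For $t_0\le0$ they map ancient solutions to ancient solutions. We call \eqref{sym} \emph{Galilean} if $\lambda=1$ and $t_0=0$.

Convergence in $L^2_{loc}$ means convergence in $L^2$ on bounded subsets of $(-\infty,0]\times\R^d$. We write $f^*$ for the decreasing rearrangement of $|f|$, and use the inequalities $f^*(\mu)\le\mu^{-1/\rho}\|f\|_\rho$ and $(f+g)^*(2\mu)\le f^*(\mu)+g^*(\mu)$.

\subsection{Strichartz estimates}
For $2\le\rho\le\infty$ we have $\|e^{it\Delta}f\|_\rho\lesssim|t|^{-d(\frac12-\frac1\rho)}\|f\|_{\rho'}$. In particular,
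\begin{equation}\label{disp}
\|e^{it\Delta}F(f)\|_{p+2}\lesssim|t|^{-\theta}\|f\|_{p+2}^{p+1},\qquad
\|e^{it\Delta}F(f)\|_r\lesssim|t|^{s-2}\|f\|_q^{p+1}.
\end{equation}
The second kernel is integrable at infinity because $s<1$. For the first, the Hardy--Littlewood--Sobolev inequality gives
\begin{equation}\label{hls}
\big\||t|^{-\theta}*g\big\|_{L^a(\R)}\lesssim\|g\|_{L^{a/(p+1)}(\R)}.
\end{equation}
We use the Strichartz estimates, including the endpoint $L^2_tL_x^{2^*}$ of \cite{KT}. The pair $(\frac2\theta,p+2)$ is admissible. Hence a solution of $(i\partial_t+\Delta)w=F(u)$ on $J=[t_1,t_2]$ with $w(t_1)\in L^2$ satisfies
\begin{gather}
\|w\|_{L_t^\infty L_x^2\cap L_t^2L_x^{2^*}(J\times\R^d)}\lesssim\|w(t_1)\|_2+|J|^{s/2}\|u\|_{X(J)}^{p+1},\label{str}\\
\|w(t_2)\|_2^2=\|w(t_1)\|_2^2+2\Im\int_J\langle F(u),w\rangle\,dt.\label{massid}
\end{gather}
Strichartz and Sobolev also give $\|e^{it\Delta}f\|_{X(\R)}\lesssim\|f\|_{\dot H^s}$. Finally, local smoothing \cite{CS} shows that $g\mapsto e^{it\Delta}g$ is a compact map from $L^2(\R^d)$ to $L^2$ of any bounded subset of $\R\times\R^d$.

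\subsection{Concentration-compactness}
A \emph{tube} is a set $\{(t,x):|x-x_0-2t\xi_0|\le1\}$.

\begin{lemma}\label{L:tubes}
Let $g_n$ be bounded in $L^2$ and let $T,\lambda,\mu>0$. Along a subsequence, the set $\{(t,x):|t|\le T,\ |e^{it\Delta}g_n|>\lambda\}$ is covered, up to measure $\mu$, by a number of tubes that does not depend on $n$.
\end{lemma}

\begin{proof}
We use the $L^2$ profile decomposition of B\'egout--Vargas \cite{BV}. Along a subsequence, $e^{it\Delta}g_n$ is the sum of an arbitrarily small error in $L_{t,x}^{2(d+2)/d}$ and finitely many terms of modulus
\[
\lambda_n^{-d/2}\big|\phi\big(\lambda_n^{-2}(t-t_n),\lambda_n^{-1}(x-x_n-2t\xi_n)\big)\big|,\qquad\phi\in L_{t,x}^{2(d+2)/d}.
\]
Enlarging the error slightly, we may take each $\phi$ continuous and compactly supported. By Chebyshev's inequality, the error exceeds $\lambda/2$ only on a set of small measure. A term with $\lambda_n\to\infty$ tends to zero uniformly. A term with $\lambda_n\to0$ has support of vanishing measure. Any other term is supported in boundedly many tubes.
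\end{proof}

\begin{lemma}[Compactness]\label{L:comp}
Let $G_n$ be bounded in $L_t^\infty L_x^{r'}((-\infty,0)\times\R^d)$ and let $w_n=\D G_n$. Suppose that for each $T$,
\begin{equation}\label{equi}
\Big\|\int_Je^{-it\Delta}G_n(t)\,dt\Big\|_2\le C_T|J|^{s/2}\quad\text{for all intervals }J\subset[-T,0].
\end{equation}

(i) Along a subsequence, $G_n$ converges weak-$*$ to some $G$, and $w_n\to\D G$ in $L^2_{loc}$. Moreover, $w_n(t_n)\to\D G(t)$ in $\mathcal S'$ whenever $t_n\to t$.

(ii) Suppose that $\mathcal G_nw_n\to0$ in $L^2_{loc}$ for every sequence $\mathcal G_n$ of Galilean transformations. Then $w_n\to0$ in measure on $[-T,0]\times\R^d$ for every $T$.
\end{lemma}

\begin{proof}
For $\varphi\in\mathcal S$, the function $t'\mapsto\one_{t'<t}\,e^{i(t'-t)\Delta}\varphi$ lies in $L^1_{t'}L_x^r$ and depends continuously on $t$. This defines $\D G$ and gives the convergence in $\mathcal S'$.

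Fix $T$ and $\eps>0$. If $T'$ is large, the times $t'<-T'$ contribute at most $\eps$ to $w_n$ in $L_t^\infty L_x^r([-T,0]\times\R^d)$. Divide $[-T,0]$ into short intervals $[t_j,t_{j+1}]$. By \eqref{equi}, on each of them the rest of $w_n$ is within $\eps$ in $L^2$ of the free wave
\[
-ie^{it\Delta}\int_{-T'}^{t_j}e^{-it'\Delta}G_n(t')\,dt',
\]
whose data are bounded in $L^2$. Local smoothing now gives (i).

By Lemma~\ref{L:tubes} and Chebyshev's inequality, along a subsequence the set $\{|w_n|>\lambda\}$ is covered by boundedly many tubes, up to arbitrarily small measure. Under the hypothesis of (ii), its intersection with each tube has vanishing measure. This proves (ii).
\end{proof}

\section{Local well-posedness}

By interpolation, a solution in the sense of Definition~\ref{D:solution} lies in $X(J)$ for every compact $J$. The following theorem is a standard variant of \cite{CW}.

\begin{theorem}\label{T:lwp}
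Each $u_0\in\dot H^s$ generates a unique maximal-lifespan solution. If $\|u\|_{X([0,T))}\le L$, then
\[
\sup_{0\le t<T}\|u(t)\|_{\dot H^s}+S_{[0,T)}(u)\le C(L,\|u_0\|_{\dot H^s}).
\]
If in addition $T=\sup I$, then $T=\infty$ and $u$ scatters forward in time.
\end{theorem}

\begin{proof}
Let $\|u\|_Y:=\||\nabla|^su\|_{L_t^{2/\theta}L_x^{p+2}}$. The fractional chain rule \cite{ChW} bounds $|\nabla|^sF(u)$ in the dual Strichartz space by $C\|u\|_X^p\|u\|_Y$. Combine this with \eqref{disp} and \eqref{hls}. On any interval where the free evolution has $X$ norm at most a small constant $\delta$, the Duhamel map is then a contraction on
\[
\{\|u\|_X\le2\delta,\ \|u\|_Y\le C\|u_0\|_{\dot H^s}\}
\]
in the metric of $X$. The same difference estimate gives uniqueness in $X$.

On an interval where $\|u\|_X$ is small, \eqref{hls} shows that the free evolution from the left endpoint is small in $X$ as well. Subdividing $[0,T)$ therefore bounds all Strichartz norms of $|\nabla|^su$. It also shows that $e^{-it\Delta}u(t)$ converges in $\dot H^s$ as $t\uparrow T$. The claims follow.
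\end{proof}

To treat solutions and ancient solutions together, we consider functions $u,v$, locally in $X$, that satisfy
\begin{equation}\label{setting}
u=v+\D\big(\one_{t>t_-}F(u)\big),\qquad\|u(t)\|_q\le K\qquad\text{for }t>t_-.
\end{equation}
For a solution, $v$ is the free evolution of $u(t_-)$. For an ancient solution, $t_-=-\infty$ and $v=0$.

\begin{lemma}\label{L:reg}
Assume \eqref{setting}. If $\Phi_u(t)<\infty$ and $0<T\le t-t_-$, then
\begin{equation}\label{pw}
\Phi_u(t)\lesssim\Phi_v(t)+T^{-1/a}+\int_{t-T}^t(t-t')^{-\theta}\Phi_u(t')^{p+1}\,dt'.
\end{equation}
Moreover, there are $\delta_0,C_1>0$, depending only on $K$, such that $\|u\|_{X([t_1,t_2])}\le\delta_0$ implies
\begin{equation}\label{reg}
\big\|\big(\Phi_u-C_1(t-t_1)^{-1/a}\big)_+\big\|_{L^a(t_1,t_2)}\lesssim\|v\|_{X([t_1,t_2])}.
\end{equation}
\end{lemma}

\begin{proof}
Write $u(t)=g+h$, where $h$ is the contribution of the times $t'<t-T$ to the Duhamel integral. By \eqref{disp}, $\|h\|_r\lesssim T^{s-1}$. Pairing with $F(u(t))$ gives
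\[
\Phi_u(t)^{p+2}\le\Phi_u(t)^{p+1}\|g\|_{p+2}+K^{p+1}\|h\|_r .
\]
Estimating $g$ by \eqref{disp}, we obtain \eqref{pw}.

For \eqref{reg}, take $t_1=0$ and write $\Phi_u=\Phi_1+\Phi_2$, where $\Phi_1=\min\{\Phi_u,C_1t^{-1/a}\}$. Splitting the integral at $t-t'=\eps t$ gives
\[
\int_{t/2}^t(t-t')^{-\theta}\Phi_1(t')^{p+1}\,dt'\lesssim\big(\eps^{1-\theta}C_1^{p+1}+\eps^{-\theta}\delta_0^{p+1}\big)t^{-1/a}.
\]
Choose $C_1$ large, then $\eps$ small, and then $\delta_0$ small. Now \eqref{pw} with $T=t/2$ yields $\Phi_2\lesssim\Phi_v+|t|^{-\theta}*\Phi_2^{p+1}$. By \eqref{hls}, $\|\Phi_2\|_{L^a}\lesssim\|v\|_X+\delta_0^p\|\Phi_2\|_{L^a}$, and the last term can be absorbed.
\end{proof}

\section{Reduction to ancient solutions}\label{S:red}

\begin{proposition}[Extraction]\label{P:ext}
Let $u_n,v_n$ satisfy \eqref{setting} on $(t_-^n,0]$, where $t^n_-\to-\infty$ or $t_-^n=-\infty$. Suppose that for some $C$ and every $T$,
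\[
\|v_n\|_{X([-T,0])}+\|(\Phi_{u_n}-C)_+\|_{L^a(-T,0)}\to0,
\]
and that $\liminf\|u_n\|_{X([-T_0,0])}>0$ for some $T_0$. Then, after Galilean transformations, a subsequence of $u_n$ converges in $L^2_{loc}$ to a nonzero ancient solution $U$ with $\Phi_U\le C$.

The hypotheses hold in particular for ancient solutions with $\|u_n(t)\|_q\le K$, $\Phi_{u_n}(0)\geq\frac12$, and $\Phi_{u_n}\le4$ on $[-T_n,0]$, where $T_n\to\infty$.
\end{proposition}

\begin{proof}
By \eqref{str}, Lemma~\ref{L:comp} applies to $G_n=\one_{t>t_-^n}F(u_n)$ and $w_n=u_n-v_n$. It also applies to their Galilean transforms. Let $U$ be a limit as in part (i). Along a subsequence $u_n\to U$ almost everywhere. Since $r'>1$, the weak-$*$ limit of $G_n$ is $F(U)$, and so $U=\D F(U)$. The bounds $\|U(t)\|_q\le K$ and $\Phi_U(t)\le C$ hold for almost every $t$ by Fatou's lemma, and then for every $t$ by continuity in $\mathcal S'$.

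Suppose that all such limits vanish. Fix $\lambda>0$. By Lemma~\ref{L:comp}(ii), the set $E_n=\{|w_n|>\lambda\}\cap([-T_0,0]\times\R^d)$ has vanishing measure. By \eqref{disp} and \eqref{str}, $w_n$ is bounded in $L^2([-T_0,0];L^{2^*}+L^r)$. H\"older's inequality then gives $\one_{E_n}w_n\to0$ in $L_t^1L_x^{p+2}$. On $[-T_0,0]\times\R^d$ we have
\[
|u_n|\le2|v_n|+2\one_{E_n}|w_n|+\min\{|u_n|,2\lambda\},
\]
and the last term is $O(\lambda^{1-\theta})$ in $L_x^{p+2}$. Thus $\Phi_{u_n}\to0$ in $L^1(-T_0,0)$. Since $(\Phi_{u_n}-C)_+\to0$ in $L^a$, it follows that $\Phi_{u_n}\to0$ in $L^a(-T_0,0)$. This is a contradiction.

For the last assertion, apply \eqref{pw} at $t=0$ with $T=T_0$ large. This gives $\int_{-T_0}^0|t|^{-\theta}\Phi_{u_n}^{p+1}\,dt\gtrsim1$. As $\Phi_{u_n}\le4$, the $X$ norm is bounded below.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:red}]
Suppose that every bounded ancient solution vanishes. Let $u$ be a solution on a compact interval $[0,T]$ with $\|u(t)\|_q\le K$, and let $v=e^{it\Delta}u_0$. By Theorem~\ref{T:lwp}, it suffices to bound $\|u\|_{X([0,T])}$ in terms of $K$ and $\|u_0\|_{\dot H^s}$.

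\textbf{Step 1.} We claim that there is $\eta=\eta(K)\in(0,1)$ with the following property. If $J=[t_0,t_1]\subset[0,T]$ and $\|v\|_{X(J)}\le\eta$, then
\begin{equation}\label{typeI}
\|u\|_{X([t-\eta(t-t_0),t])}\le\delta_0\quad\text{for all }t\in J.
\end{equation}

Otherwise there is a counterexample for each $\eta=1/n$. Among the intervals $[t',t]\subset J$ on which its $X$ norm equals $\delta_0$, choose one that maximizes $(t-t_0)/(t-t')$. The maximum is at least $n$. Translate and rescale so that this interval becomes $[-1,0]$; then $t_0\le-n$.

By maximality, the $X$ norm on $[t-\frac12,t]$ is at most $\delta_0$ for every $t\in[t_0/2,0]$. By \eqref{reg}, the rescaled solutions satisfy the hypotheses of Proposition~\ref{P:ext}. We obtain a nonzero bounded ancient solution, which is a contradiction.

\textbf{Step 2.} For $J$ as in Step 1, we bound $\|u\|_{X(J)}$ in terms of $K$ and $\|u(t_0)\|_{\dot H^s}$. In this step, constants may depend on both quantities.

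Translate so that $t_0=0$, and let $\tilde v$ be the free evolution of the data at this time. Put $\rho=(1-\eta)^{-1/2}$, and for $j\le0$ let
\[
\tau_j=\rho^jt_1,\quad J_j=[\tau_{j-1},\tau_j],\quad y_j=\|u\|_{X(J_j)},\quad\eps_j=\|\tilde v\|_{X(J_j)}.
\]
By \eqref{typeI}, $\|u\|_{X(J_{j-1}\cup J_j)}\le\delta_0$. The sequences $\eps_j$ and $\tilde\eps_j:=\sum_{i\le j}\rho^{(i-j)s}\eps_i$ have bounded $\ell^a$ norm.

Fix $j$ and rescale so that $\tau_j=1$. Let $w=u-\tilde v$. Since $\Im\langle F(u),u\rangle=0$, \eqref{massid} and H\"older's inequality give
\[
\sup_{0\le t\le1}\|w(t)\|_2^2\le2\int_0^1\Phi_u^{p+1}\Phi_{\tilde v}\,dt\lesssim\tilde\eps_j.
\]
Summing \eqref{str} over the intervals $J_i$ gives $\|w\|_{L_t^2L_x^{2^*}([0,1]\times\R^d)}\lesssim1$. By interpolation, $\|\Phi_u\|_{L^1(J_j)}\lesssim\tilde\eps_j^{(1-\theta)/2}$. On the other hand, \eqref{reg} gives $\|(\Phi_u-C)_+\|_{L^a(J_j)}\lesssim\eps_{j-1}+\eps_j$ for some $C=C(K)$. Hence
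\[
y_j\lesssim\tilde\eps_j^{(1-\theta)/(2a)}.
\]
Therefore, for each $\delta>0$, the number of $j$ with $y_j>\delta$ is $O_\delta(1)$.

Finally, Duhamel's formula with \eqref{disp} and \eqref{hls} gives
\[
y_j\lesssim\eps_j+\sum_{i\le j}\rho^{(i-j)(\theta-1/a)}y_i^{p+1}.
\]
Thus $\|y\|_{\ell^a}\le C\delta^p\|y\|_{\ell^a}+C_\delta$. As $\|y\|_{\ell^a}=\|u\|_{X(J)}$ is finite, a small choice of $\delta$ gives the desired bound.

\textbf{Step 3.} Divide $[0,T]$ into intervals on which $\|v\|_X\le\eta$. Their number is bounded in terms of $K$ and $\|u_0\|_{\dot H^s}$. Apply Step 2 and Theorem~\ref{T:lwp} to each of them in turn.
\end{proof}

\section{Minimal ancient solutions}\label{S:min}

\subsection{The mass identity}
Let $U$ be an ancient solution, and abbreviate $F(t)=F(U(t))$. For intervals $J'$ and $J$, with $J'$ to the left of $J$ and $J$ bounded, define
\[
g_J:=\int_Je^{-it\Delta}F(t)\,dt,\qquad B(J,J'):=\int_J\int_{J'}\langle F(t),e^{i(t-t')\Delta}F(t')\rangle\,dt'\,dt.
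\]
By \eqref{str}, $g_J\in L^2$. If $J'$ is also bounded, then $B(J,J')=\langle g_J,g_{J'}\rangle$.

\begin{lemma}\label{L:mass}
For $J=[t_1,t_2]$ we have
\begin{equation}\label{dd}
\|g_J\|_2^2=-2\Re B\big(J,(-\infty,t_1]\big).
\end{equation}
Consequently, if $\sup_t\|U(t)\|_q\le K$, then
\begin{equation}\label{holder}
\|e^{-it_2\Delta}U(t_2)-e^{-it_1\Delta}U(t_1)\|_2=\|g_J\|_2\lesssim|J|^{s/2}.
\end{equation}
\end{lemma}

\begin{proof}
For $t\geq t_1$ write $U=v+w$, where $v=\D(\one_{t<t_1}F)$. Then $\Im\langle F,w\rangle=-\Im\langle F,v\rangle$, and \eqref{massid} becomes \eqref{dd}. By \eqref{disp}, the integrand of $B$ is $O(|t-t'|^{s-2})$. Integrating this bound gives \eqref{holder}.
\end{proof}

By \eqref{holder}, Lemma~\ref{L:comp} applies to any sequence $U_n$ of ancient solutions with a common $L^q$ bound. Along a subsequence, $U_n\to W$ in $L^2_{loc}$ and $U_n(t_n)\rightharpoonup W(t)$ whenever $t_n\to t$. We abbreviate this as $U_n\to W$. The limit is weakly continuous in $L^q$, and it satisfies $W=\D F(W)$ and \eqref{holder}. However, $\Phi_W$ need not be locally bounded.

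\subsection{A dichotomy}
For the rest of this section and in Section~\ref{S:mass}, assume that a nonzero bounded ancient solution exists. Let $K_c$ be the infimum of $\sup_t\|U(t)\|_q$ over all such solutions. Let $\A$ be the set of ancient solutions, bounded or not, with $\sup_t\|U(t)\|_q\le K_c$.

The set $\A$ has a nonzero element. Indeed, translate and rescale a minimizing sequence so that $\Phi\le1$ and $\Phi(0)\geq\frac12$, and apply Proposition~\ref{P:ext}.

\begin{proposition}\label{P:dich}
Suppose that $U_n\in\A$ and $U_n\to W$. Then one of the following holds.

(a) $W\equiv0$.

(b) $W(t)\neq0$ for every $t\le0$, the functions $\Phi_{U_n}$ are uniformly bounded on compact intervals, and $W\in\A$.
\end{proposition}

\begin{proof}
We first show that if $t_n\to t_*$ and $\Phi_{U_n}(t_n)\to\infty$, then $W(t_*)=0$. Suppose not. Then there are $\varphi\in C_c^\infty$ and $\tau>0$ such that $|\langle U_n(t),\varphi\rangle|\geq2$ on $[t_n-\tau,t_n]$ for large $n$. The region $\{|U_n|>\Lambda\}$ contributes at most $\Lambda^{1-q}K_c^q\|\varphi\|_\infty$ to this pairing. Hence there are $\Lambda,c>0$ such that
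\begin{equation}\label{left}
\int_{|U_n(t)|>\Lambda}|U_n(t)|^q\,dx\le K_c^q-c\qquad\text{for }t\in[t_n-\tau,t_n].
\end{equation}

We now select a time as in the doubling lemma of \cite{PQS}. Choose $t_n'\in[t_n-\tau,t_n]$ at which $(t-t_n+\tau)^{1/a}\Phi_{U_n}(t)$ is at least half its supremum over that interval. This supremum tends to infinity. Apply \eqref{sym} with $t_0=t_n'$ and $\lambda_n=\Phi_{U_n}(t_n')^{-a/2}$. Then
\[
T_n:=\tfrac12\lambda_n^{-2}(t_n'-t_n+\tau)\to\infty,\qquad\text{and so}\qquad\lambda_n\to0.
\]
The new solutions have $\Phi(0)=1$ and $\Phi\le4$ on $[-T_n,0]$. Proposition~\ref{P:ext} yields a nonzero bounded ancient solution $\tilde U$. After rescaling, the threshold in \eqref{left} is $\Lambda\lambda_n^{2/p}$, which tends to zero. Fatou's lemma therefore gives $\|\tilde U(t)\|_q^q\le K_c^q-c$ for almost every $t$, and hence for every $t$. This contradicts the definition of $K_c$.

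Now let $\Omega=\{t\le0:W(t)\neq0\}$, a relatively open set. By what we just proved, the $\Phi_{U_n}$ are uniformly bounded on compact subsets of $\Omega$, and so is $\Phi_W$. Suppose that a component of $\Omega$ has a finite endpoint $t_*\notin\Omega$. By \eqref{holder},
\[
\|W(t)\|_2\lesssim|t-t_*|^{s/2}.
\]
By \eqref{massid}, the mass of $W$ is constant on that component. So $W$ vanishes there, which is absurd. Thus $\Omega$ is either empty or all of $(-\infty,0]$.
\end{proof}

Applied to a constant sequence, the proposition shows that a nonzero element of $\A$ does not vanish at any time.

\subsection{Removing the large scales}
We measure concentration at the scale $\lambda$ by
\[
\beta_U(t,\lambda):=\sup_{x_0,\xi_0}\Big|\int\lambda^{2/p}U(t,x_0+\lambda x)e^{-ix\cdot\xi_0-|x|^2}\,dx\Big|.
\]
This quantity vanishes only if $U(t)=0$, and it is lower semicontinuous under weak convergence. The transformation \eqref{sym} replaces it by $(t,\lambda')\mapsto\beta_U(t_0+\lambda^2t,\lambda\lambda')$. Also $\beta_U(t,\lambda)\lesssim\lambda^{2/p-d/\rho}\|U(t)\|_\rho$ for every $\rho\geq1$. Approximating $U(0)$ in $L^q$ by integrable functions, we see that
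\begin{equation}\label{betazero}
\beta_U(0,\lambda)\to0\quad\text{as }\lambda\to\infty.
\end{equation}

\begin{proposition}\label{P:scales}
For every $\delta>0$ there is a nonzero $W\in\A$ such that $\beta_W(t,\lambda)\le\delta$ for all $t\le0$ and $\lambda\geq1$.
\end{proposition}

\begin{proof}
Fix a nonzero $U\in\A$. For each $\Lambda$ we claim that
\begin{equation}\label{betacone}
\sup_{-\Lambda\lambda^2\le t\le0}\beta_U(t,\lambda)\to0\quad\text{as }\lambda\to\infty.
\end{equation}
If not, suitable transformations \eqref{sym} with $t_0=0$ and $\lambda\to\infty$ produce a limit that is nonzero at some time in $[-\Lambda,0]$. By \eqref{betazero} this limit vanishes at time $0$, contrary to Proposition~\ref{P:dich}.

We may assume that $\delta<\sup\beta_U$. For large $T$ define
\[
\ell(T):=\sup\{\lambda:\beta_U(t,\lambda)>\delta\text{ for some }t\in[-T,0]\}>0.
\]
By \eqref{betacone}, $\ell(T)=o(\sqrt T)$. Hence there are $T_n\to\infty$ with $\ell(2T_n)\le2\ell(T_n)$. Choose $t_n\in[-T_n,0]$ and $\lambda_n>\frac12\ell(T_n)$ with $\beta_U(t_n,\lambda_n)>\delta$.

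Apply \eqref{sym} with $t_0=t_n$ and $\lambda=\lambda_n$, choosing $x_0,\xi_0$ so that the pairing with $e^{-|x|^2}$ at time $0$ exceeds $\delta$ in modulus. A subsequence converges to a nonzero limit $W$, which lies in $\A$ by Proposition~\ref{P:dich}. Since $T_n/\lambda_n^2\to\infty$ and $4\lambda_n>\ell(2T_n)$, we have $\beta_W(t,\lambda)\le\delta$ for all $t\le0$ and $\lambda\geq4$. One more rescaling completes the proof.
\end{proof}

Below we often split $F=F^1+F^2$ with $F^1\in L^1_{t,x}$ and $F^2\in L^1_tL^2_x$ on a bounded time interval $J$. We then write $g_J=g_J^1+g_J^2$. Both pieces lie in $L^2$, and
\begin{equation}\label{split}
\begin{gathered}
\|g_J^2\|_2\le\|F^2\|_{L_t^1L_x^2(J\times\R^d)},\\
|\langle g_J^1,g_{J'}^1\rangle|\lesssim\operatorname{dist}(J,J')^{-d/2}\|F^1\|_{L^1(J\times\R^d)}\|F^1\|_{L^1(J'\times\R^d)}.
\end{gathered}
\end{equation}

\begin{lemma}\label{L:vanish}
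(i) Suppose that $U_n\in\A$ and $\beta_{U_n}(t_*,1)\to0$ for some $t_*\le0$. Then for every bounded interval $J$, the corresponding functions $g_J$ tend to zero in $L^2$.

(ii) For every $\eps>0$ there is $\delta>0$ such that if $U\in\A$ and $\beta_U(t,R)\le\delta$, then $U(t)^*(R^d)\le\eps R^{-2/p}$.
\end{lemma}

\begin{proof}
(i) Every limit of Galilean transforms of $U_n$ vanishes at $t_*$. By Proposition~\ref{P:dich}, it vanishes identically. By Lemma~\ref{L:comp}(ii), $U_n\to0$ in measure on each slab $[-T,0]\times\R^d$. Split $F(U_n)=F^1+F^2$ according to whether $|U_n|>1$ or not. Since $p+1<q<2(p+1)$, we have $F^1\to0$ in $L^1_{t,x}$ and $F^2\to0$ in $L^2_{t,x}$ on each slab.

Let $J=[t_1,t_2]$, and cut the past in \eqref{dd} at the times $t_1-A$ and $t_1-A^{-1}$. The oldest part contributes $O_J(A^{s-1})$ by \eqref{disp}. The most recent part contributes $O_J(A^{-s/2})$ by \eqref{holder}. The middle part tends to zero by \eqref{split} and \eqref{holder}. Now let $A\to\infty$.

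(ii) By symmetry we may take $t=0$ and $R=1$. For each $T$, the function $U(0)$ is the sum of $-ig_{[-T,0]}$ and a function with $L^r$ norm $O(T^{s-1})$. The claim follows from (i).
\end{proof}

\section{Finite mass and compactness}\label{S:mass}

We begin with a scale-invariant estimate that bounds $U$ linearly in terms of $F(U)$.

\begin{lemma}\label{L:linear}
Let $U\in\A$, and let $\omega(R)=\omega_0+\omega_1R^{-s/2}$ with $\omega_0>0$ and $\omega_1\geq0$. Suppose that
\[
F(t)^*(R^d)\le\omega(R)R^{-2-2/p}\quad\text{for all }t\le0\text{ and }R>0.
\]
Then $U(t)^*(R^d)\le C_2\,\omega(R)R^{-2/p}$ for all $t$ and $R$, where $C_2$ does not depend on $\omega$.
\end{lemma}

\begin{proof}
To \emph{split at scale $R$} means to write $F=F^1+F^2$, where $F^1$ is the restriction of $F$ to $\{|F|>\omega(R)R^{-2-2/p}\}$. At each time this set has measure at most $R^d$. Since $2+\frac2p=\frac d2+2-s$, integrating the rearrangement gives
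\begin{equation}\label{pieces}
\|F^1\|_1\lesssim\omega(R)R^{\frac d2+s-2},\quad\|F^2\|_2\lesssim\omega(R)R^{s-2},\quad\|F^2\|_{(2^*)'}\lesssim\omega(R)R^{s-1}.
\end{equation}
Let $\Gamma\geq1$ be the least constant such that $\|g_J\|_2\le\Gamma\omega(R)R^s$ whenever $|J|\le R^2$. It is finite by \eqref{holder}, because $\omega_0>0$. By \eqref{split} and \eqref{pieces}, both pieces of $g_J$ at scale $R$ obey the same bound up to a constant.

Suppose that $|J|\le R^2$ and $\operatorname{dist}(t,J)\gtrsim R^2$. We claim that
\begin{equation}\label{far}
\|e^{it\Delta}g_J\|_{2^*}\lesssim\Gamma\omega(R)R^{s-1}.
\end{equation}
Split at scale $R$. For $g_J^2$, use the dispersive estimate from $L^{(2^*)'}$ to $L^{2^*}$. For $g_J^1$, interpolate the $L^2$ bound with $\|e^{it\Delta}g_J^1\|_\infty\lesssim\omega(R)R^{s-d/2}$. This proves \eqref{far}.

Next suppose that $R'\geq R$, $|J|\le R^2$, $|J'|\le R'^2$, and $\operatorname{dist}(J,J')\gtrsim R'^2$. Split at scale $R$ on $J$, and at scale $R'^2/R$ on $J'$. As $\omega$ is nonincreasing, \eqref{split}, \eqref{pieces}, and \eqref{far} give
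\begin{align*}
|\langle g_J^2,g_{J'}\rangle|&\lesssim\omega(R)R^{s+1}\cdot\Gamma\omega(R)R'^{s-1},\\
|\langle g_J^1,g_{J'}^2\rangle|&\lesssim\Gamma\omega(R)R^s\cdot\omega(R)R'^2(R'^2/R)^{s-2},\\
|\langle g_J^1,g_{J'}^1\rangle|&\lesssim R'^{-d}\cdot\omega(R)R^{\frac d2+s}\cdot\omega(R)R'^2(R'^2/R)^{\frac d2+s-2}.
\end{align*}
Therefore
\begin{equation}\label{cross}
|B(J,J')|\lesssim\Gamma\omega(R)^2R^{2s}(R/R')^{1-s}.
\end{equation}

Now apply \eqref{dd} to $J=[t_1,t_2]$ with $|J|\le R^2$, and let $\eta>0$ be small. By Cauchy--Schwarz, the portion $[t_1-\eta^2R^2,t_1]$ of the past contributes at most $2\eta^{s/2}\Gamma^2\omega(R)^2R^{2s}$. Divide the rest of the past at the times $t_1-4^jR^2$, $j\geq0$, and use \eqref{cross} with $R'=2^jR$. We obtain
\[
\Gamma^2\le1+2\eta^{s/2}\Gamma^2+C_\eta\Gamma,\qquad\text{so that}\qquad\Gamma\lesssim1.
\]

Finally, the times $[t-R^2,t]$ contribute $O(\omega(R)R^s)$ to $U(t)$ in $L^2$. By \eqref{far} and a dyadic summation, the earlier times contribute $O(\omega(R)R^{s-1})$ in $L^{2^*}$. Both contributions have rearrangement $O(\omega(R)R^{s-d/2})$ at $R^d/2$, and $s-\frac d2=-\frac2p$.
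\end{proof}

\begin{proposition}\label{P:finite}
There is a nonzero $U\in\A$ with finite mass.
\end{proposition}

\begin{proof}
Choose $\eps>0$ with $C_2\eps^p\le\frac12$. By Proposition~\ref{P:scales} and Lemma~\ref{L:vanish}(ii), there is a nonzero $U\in\A$ for which
\[
e(R):=\sup_{t\le0}R^{2/p}U(t)^*(R^d)
\]
satisfies $e(R)\le\eps$ for $R\geq1$. Also $e(R)\le K_c$ for all $R$.

\textbf{Step 1: breaking the scaling.} Suppose that $e\le\omega_0+\omega_1R^{-s/2}$ with $\omega_0>0$. Considering $R\geq1$ and $R<1$ separately, we find
\[
e^{p+1}\le\eps^p\omega_0+(\eps^p\omega_1+K_c^{p+1})R^{-s/2}.
\]
Since $F(t)^*=(U(t)^*)^{p+1}$, Lemma~\ref{L:linear} gives
\[
e\le\tfrac12\omega_0+(\tfrac12\omega_1+C_2K_c^{p+1})R^{-s/2}.
\]
Iterating from $(\omega_0,\omega_1)=(K_c,0)$, we obtain $e(R)\lesssim\min\{1,R^{-s/2}\}$. Hence $U\in L_t^\infty L_x^\rho$ for some $\rho\in(p+1,q)$.

\textbf{Step 2: iteration.} Suppose that $U\in L_t^\infty L_x^\rho$ with $p+1\le\rho\le q$, and put
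\[
\gamma=\gamma(\rho):=\tfrac{d(p+1)}\rho-\tfrac d2>1.
\]
By the dispersive estimate, the integrand of $B$ is $O_U(|t-t'|^{-\gamma})$.

If $\gamma<2$, then \eqref{dd} shows that the times $[t-R^2,t]$ contribute $O_U(R^{2-\gamma})$ to $U(t)$ in $L^2$. The earlier times contribute $O_U(R^{2-2\gamma})$ in $L^{\tilde r}$, where $d/\tilde r=\frac d2-\gamma$. Thus $U(t)^*(R^d)\lesssim_UR^{2-\gamma-d/2}$. It follows that $U\in L_t^\infty L_x^{\tilde\rho}$ whenever
\begin{equation}\label{gain}
\tfrac dq\le\tfrac d{\tilde\rho}<\gamma+\tfrac d2-2=\tfrac d\rho+2\big(\tfrac q\rho-1\big).
\end{equation}

Let $\rho_*<q$ be the infimum of the exponents $\rho\in[p+1,q]$ with $U\in L_t^\infty L_x^\rho$. Suppose that $\gamma(\rho_*)\le2$. Since $\gamma(p+1)=\frac d2>2$, we have $\rho_*>p+1$. Letting $\rho\downarrow\rho_*$ in \eqref{gain} then contradicts the definition of $\rho_*$.

We may therefore choose $\rho$ with $\gamma(\rho)>2$. The function $\min\{|t-t'|^{s-2},|t-t'|^{-\gamma}\}$ is integrable on the quadrant $t'<t_1<t$. By \eqref{dd}, $\|g_J\|_2$ is bounded uniformly in $J$. Since $-ig_{[-T,t]}\to e^{-it\Delta}U(t)$ in $\mathcal S'$ as $T\to\infty$, we conclude that $U(t)\in L^2$.
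\end{proof}

\begin{lemma}\label{L:lower}
If $U\in\A$ is nonzero and has finite mass, then $\inf_{t\le0}\beta_U(t,1)>0$ and $U$ is bounded.
\end{lemma}

\begin{proof}
By conservation of mass, $U\in L_t^\infty L_x^\rho$ for $\rho=\max\{2,p+1\}$. For this exponent, $\gamma:=\gamma(\rho)=\min\{q,\frac d2\}>2$.

Suppose that $\beta_U(t_n,1)\to0$. Since $U$ does not vanish at any time, $t_n\to-\infty$. Fix $T$ and apply Lemma~\ref{L:vanish}(i) to $U(t_n+T+\cdot)$ with $t_*=-T$. This gives
\[
B([t_n,t_n+T],[t_n-T,t_n])\to0.
\]
The rest of the integral in \eqref{dd} for $J=[t_n,0]$ is $O_U(T^{2-\gamma})$. As $T$ is arbitrary, $g_{[t_n,0]}\to0$ in $L^2$. Thus $U(0)=0$, which is a contradiction.

Now let $t_n\le0$ be arbitrary. By the lower bound on $\beta_U$, suitable Galilean transforms of $U(t_n+\cdot)$ have a nonzero limit along a subsequence. Proposition~\ref{P:dich} shows that $\Phi_U(t_n)$ is bounded along that subsequence. Hence $\Phi_U$ is bounded.
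\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sol}]
Let $\mathcal B$ be the set of nonzero $U\in\A$ with finite mass and $\Phi_U\le1$. It is nonempty by Proposition~\ref{P:finite}, Lemma~\ref{L:lower}, and scaling. Let $m$ be the infimum of the mass on $\mathcal B$.

Rescaling an element of $\mathcal B$ so that $\sup\Phi=1$ requires $\lambda\geq1$, and so does not increase its mass. After time translations, we thus obtain a minimizing sequence with $\Phi(0)\geq\frac12$. Proposition~\ref{P:ext} yields $W\in\mathcal B$ with mass $m$.

By Lemma~\ref{L:lower}, we can choose $x_k,\xi_k$ so that the functions \eqref{Wk} satisfy $|\langle W_k(0),e^{-|x|^2}\rangle|\geq c>0$. Take any integers $k_n\le0$ and any $t_n\in[-1,0]$. Along a subsequence, $t_n\to t$ and $W_{k_n}\to\tilde W\in\mathcal B$. The mass of $\tilde W$ is at most $m$, and therefore equals $m$. So the weak convergence $W_{k_n}(t_n)\rightharpoonup\tilde W(t)$ is strong in $L^2$.
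\end{proof}

\section{A long-time Strichartz estimate}\label{S:lts}

From now on, $W$ is as in Theorem~\ref{T:sol}, and constants may depend on $W$. Its mass is constant and nonzero. Since $\Phi_W$ is bounded, the set of all $W_k(t)$ with $-1\le t\le0$ is precompact in $L^\rho$ for $2\le\rho<p+2$.

Up to a translation and a phase, $W_k(-1)$ and $W_{k-1}(0)$ differ by the modulation $e^{ix\cdot(\xi_k-\xi_{k-1})}$. Compactness therefore forces $|\xi_k-\xi_{k-1}|\lesssim1$. Let $\xi(t)$ be the first coordinate of the piecewise linear interpolant of the $\xi_k$, so that $|\xi'|\lesssim1$. For $0<h\le1$, define
\begin{gather*}
\psi_h(t,x):=e^{-ih\xi(t)}W(t,x+he_1)-W(t,x),\\
V_h:=|W|^p+|W(\cdot+he_1)|^p.
\end{gather*}
By \emph{frame $k$} we mean the result of applying the transformation in \eqref{Wk}. In this frame, for $-1\le t\le0$, the function $\psi_h$ takes the form
\[
e^{iO(h)}W_k(t,x+he_1)-W_k(t,x),
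\]
with a phase that does not depend on $x$. Hence it is $O(h)$ in $H^{-1}(\R^d)$ in that frame. Moreover, by compactness,
\[
\eps(h):=\sup_{0<h'\le h}\ \sup_{t\le0}\|\psi_{h'}(t)\|_2\to0\quad\text{as }h\to0.
\]

\begin{proposition}\label{P:lts}
For every integer $T\geq1$ and $0<h\le1$,
\[
\int_{-T}^0\int V_h|\psi_h|^2\,dx\,dt\lesssim\eps(h)^2+h^2T^2.
\]
\end{proposition}

\begin{proof}
Choose $r_1<2^*<r_2$ so close to $2^*$ that the exponents defined by $1/\rho_{ij}=1-1/r_i-1/r_j$ satisfy $2<p\rho_{ij}<p+2$. This is possible because $p\rho_{ij}=q$ when $r_i=r_j=2^*$. Let $Z=L^{r_1}+L^{r_2}$ and $Z'=L^{r_1'}\cap L^{r_2'}$. Then $L^{2^*}\subset Z$, and
\begin{equation}\label{Z}
\|e^{it\Delta}\|_{Z'\to Z}\lesssim\min\{|t|^{-\gamma_1},|t|^{-\gamma_2}\},\qquad\gamma_1<1<\gamma_2.
\end{equation}
In particular, $\D$ is bounded from $L_t^2Z'$ to $L_t^2Z$.

Multiplication by $V_h$ is uniformly bounded from $Z$ to $Z'$. In frame $k$, compactness lets us approximate $V_h$ in every $L^{\rho_{ij}}$ by a bounded function supported in a fixed ball. So for each $\eta>0$ there are a ball $\mathbb B$ and a constant $C_\eta$ such that, in every frame and for $-1\le t\le0$,
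\begin{equation}\label{Vh}
\|V_hf\|_{Z'}\le\eta\|f\|_Z+C_\eta\|f\|_{L^2(\mathbb B)}.
\end{equation}

Write $\psi=\psi_h$. It solves
\[
(i\partial_t+\Delta)\psi=F(W+\psi)-F(W)+h\xi'(t)(W+\psi).
\]
Let $H=\one_{[-T,0]}(F(W+\psi)-F(W))$, so that $|H|\lesssim V_h|\psi|$. By \eqref{str}, $H\in L_t^2Z'$. On $[-T,0]$ write $\psi=\psi^0+\D H$. Placing the last term of the equation in $L_t^1L_x^2$, we obtain from Strichartz that
\begin{equation}\label{psi0}
\|\psi^0\|_{L_t^2L_x^{2^*}}\lesssim\eps(h)+hT.
\end{equation}

Fix $\gamma_3\in(1,\gamma_2)$. Set $J_k=[k-1,k]$ and
\[
y_k:=\sum_{j\le k}(1+k-j)^{-\gamma_3}\|H\|_{L^2(J_j;Z')},\qquad\text{so that}\qquad\|y\|_{\ell^2}\lesssim\|H\|_{L_t^2Z'}.
\]
The map $H\mapsto\D H$ is compact from the space normed by $y_0$ into $L^2(J_0\times\mathbb B)$. Indeed, by \eqref{Z} the times $t<-A$ contribute $O(A^{\gamma_3-\gamma_2})$ to its operator norm. For intervals $J\subset[-A,0]$, Strichartz gives
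\[
\Big\|\int_Je^{-it\Delta}H\,dt\Big\|_2\lesssim|J|^{(1-\gamma_1)/2}\|H\|_{L^2(J;L^{r_1'})}.
\]
The contribution of these times is therefore compact, as in the proof of Lemma~\ref{L:comp}(i).

By Ehrling's lemma, for each $\eta'>0$ we have, in frame $k$ (where $J_k$ becomes $J_0$),
\[
\|\D H\|_{L^2(J_0\times\mathbb B)}\le\eta'y_k+C_{\eta',\mathbb B}\|\D H\|_{L^2(J_0;H^{-1}(\mathbb B))}.
\]
In the last term, write $\D H=\psi-\psi^0$ and recall that $\psi$ is $O(h)$ in $H^{-1}$. Combining this with \eqref{Vh} and taking $\eta'=\eta/C_\eta$, we obtain, for $J_k\subset[-T,0]$,
\[
\|H\|_{L^2(J_k;Z')}\lesssim\eta\|\psi\|_{L^2(J_k;Z)}+\eta y_k+C'_\eta\big(h+\|\psi^0\|_{L^2(J_k;L^{2^*})}\big).
\]

Now take the $\ell^2$ norm in $k$, and use $\|\psi\|_{L_t^2Z}\lesssim\|\psi^0\|_{L_t^2L_x^{2^*}}+\|H\|_{L_t^2Z'}$. For small $\eta$, the terms involving $H$ on the right can be absorbed. By \eqref{psi0}, we conclude that $\|\psi\|_{L_t^2Z}\lesssim\eps(h)+hT$. Since $\int V_h|\psi|^2\,dx\lesssim\|\psi\|_Z^2$, the proposition follows.
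\end{proof}

\section{The soliton scenario}\label{S:mor}

We now prove Theorem~\ref{T:none}. This is the only place where the defocusing sign is used.

Let $\Psi(t,x,y)=W(t,x)W(t,y)$. It solves
\[
i\partial_t\Psi=-\Delta_{x,y}\Psi+(|W(x)|^p+|W(y)|^p)\Psi.
\]
Put $z=\frac12(x_1-y_1)$ and $D=-i(\partial_{x_1}-\partial_{y_1})$, so that $D=-i\partial_z$. Then $-\Delta_{x,y}-\frac12D^2$ commutes with $z$ and $D$. For parameters $R,N\geq1$, define
\[
b(z)=R\tanh(z/R),\qquad\mu(\zeta)=2N^2\int_0^{1/N}\sin(h\zeta)\,dh,\qquad\nu(\zeta)=2N\sin\tfrac\zeta{2N}.
\]
The functions $\mu$ and $\nu$ are bounded and $1$-Lipschitz, and $\zeta\mu(\zeta)=\nu(\zeta)^2$. Our Morawetz action is
\[
M(t):=\Re\langle\mu(D)\Psi,b(z)\Psi\rangle_{L^2(\R^{2d})}.
\]

The operator $e^{ihD}$ is the translation $(x,y)\mapsto(x+he_1,y-he_1)$. Changing variables therefore gives
\begin{equation}\label{M}
M(t)=N^2\int_0^{1/N}\iint b_h(z)\Im\big(Q_h(x)\overline{Q_h(y)}\big)\,dx\,dy\,dh,
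\end{equation}
where
\begin{gather*}
b_h(z):=b(z+\tfrac h2)+b(z-\tfrac h2),\\
Q_h(x):=e^{-ih\xi(t)}W(x+he_1)\overline{W(x)}=|W(x)|^2+\psi_h(x)\overline{W(x)}.
\end{gather*}
The phase $e^{-ih\xi(t)}$ cancels in \eqref{M}, so it plays no role when we differentiate in time. Write $\eps=\eps(1/N)$. Since $\|Q_h-|W|^2\|_1\lesssim\eps$ for $h\le1/N$, we have
\begin{equation}\label{Mbound}
|M(t)|\lesssim RN\eps.
\end{equation}

\begin{proposition}[Interaction Morawetz inequality]\label{P:mor}
There are $c,C>0$, independent of $R$ and $N$, such that for almost every $t\le0$,
\[
M'(t)\geq c-C\big(R^{-2}+\eps+N^{-1}\big)-CRN^2\int_0^{1/N}\int V_h|\psi_h|^2\,dx\,dh.
\]
\end{proposition}

\begin{proof}
We compute the contributions of the Laplacian and of the nonlinearity separately. The first is the quadratic form of a bounded operator on $L^2$. The second involves only pairings of $F(W)\in L^{(p+2)'}$ with $W\in L^{p+2}$ in one variable, and $L^2$ pairings in the other. The computation is thus justified by mollifying $W$ in space and passing to the limit. This also shows that $M$ is Lipschitz.

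\textbf{The linear part.} The contribution of the Laplacian is the quadratic form of the operator $\frac i4[D^2,\,b\mu(D)+\mu(D)b]$. In the Fourier variable dual to $z$, its kernel is $k(\zeta-\zeta')$ times $\frac14(\zeta+\zeta')(\mu(\zeta)+\mu(\zeta'))$, where convolution with $k$ represents multiplication by $b'$. We have
\begin{multline*}
\tfrac14(\zeta+\zeta')(\mu(\zeta)+\mu(\zeta'))\\
=\nu(\zeta)\nu(\zeta')+\tfrac12(\nu(\zeta)-\nu(\zeta'))^2-\tfrac14(\zeta-\zeta')(\mu(\zeta)-\mu(\zeta')).
\end{multline*}
The first term on the right contributes $\iint b'(z)|\nu(D)\Psi|^2\geq0$. The other two are $O(|\zeta-\zeta'|^2)$ uniformly in $N$, and $\int\zeta^2|k(\zeta)|\,d\zeta\lesssim R^{-2}$. By Young's inequality, the linear part is at least $-CR^{-2}$.

\textbf{The nonlinear part.} The nonlinearity contributes $-iv_hQ_h$ to $\partial_tQ_h$, where $v_h=|W(\cdot+he_1)|^p-|W|^p$. Since $b_h$ is odd, its contribution to the derivative of the double integral in \eqref{M} is
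\[
\mathcal N_h=-2\iint b_h(z)\Re\big(v_h(x)Q_h(x)\overline{Q_h(y)}\big)\,dx\,dy.
\]
For all $\alpha,\alpha'\in\C$,
\begin{multline*}
(|\alpha'|^p-|\alpha|^p)\alpha'\bar\alpha\\
=\tfrac p{p+2}\big(|\alpha'|^{p+2}-|\alpha|^{p+2}\big)+O\big((|\alpha|^p+|\alpha'|^p)|\alpha'-\alpha|^2\big).
\end{multline*}
This is immediate if $|\alpha'-\alpha|\geq\frac12|\alpha|$. Otherwise it follows from Taylor's theorem, because the first-order terms agree.

Apply this with $\alpha=W(x)$ and $\alpha'=W(x)+\psi_h(x)$, and change variables in $x$. We obtain
\begin{align*}
\mathcal N_h={}&\tfrac{2p}{p+2}\iint\big(b_h(z)-b_h(z-\tfrac h2)\big)|W(x)|^{p+2}\Re Q_h(y)\,dx\,dy\\
&+O\Big(R\int V_h|\psi_h|^2\,dx\Big).
\end{align*}
Here $b_h(z)-b_h(z-\frac h2)=hb'(z)+O(h^2)$ and $0<b'\le1$. So the first term equals
\[
\tfrac{2p}{p+2}\,h\iint b'(z)|W(x)|^{p+2}|W(y)|^2\,dx\,dy+O(h\eps+h^2).
\]
By compactness, at each time some ball of a fixed radius contains half the mass of $W$. The last integral is therefore bounded below, uniformly in $t$ and in $R\geq1$. Since $N^2\int_0^{1/N}h\,dh=\frac12$, integrating in $h$ completes the proof.
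\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:none}]
Fix $R$ so that $CR^{-2}\le c/4$. Let $0<\kappa<1$, let $T$ be a large integer, and take $N=T/\kappa$. Integrate the inequality of Proposition~\ref{P:mor} over $[-T,0]$. By \eqref{Mbound} and Proposition~\ref{P:lts},
\[
\kappa N=T\lesssim N\eps+N(\eps^2+\kappa^2),
\]
with a constant that does not depend on $\kappa$ or $T$. Divide by $N$ and let $T\to\infty$, so that $\eps=\eps(1/N)\to0$. This gives $\kappa\lesssim\kappa^2$, which is false for small $\kappa$.
\end{proof}

Theorems~\ref{T:red}, \ref{T:sol}, and~\ref{T:none} together prove Theorem~\ref{T:main}.

\end{document}
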